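\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Eq}{Eq}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title[On equalizers of two monomorphisms of free groups]
{On equalizers of two monomorphisms\\ of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g,h : F \to F'$ be monomorphisms of finitely generated free groups and let $\Eq(g,h)$ be the subgroup on which they agree. We prove that no algorithm decides whether $\Eq(g,h)$ is trivial. Thus the Post correspondence problem for free groups is unsolvable for pairs of injective maps. This remains true when both images have index 2 in $F'$, the map $g$ is fixed, and $h$ varies only by an inner automorphism of $F'$. For index 1 the problem is known to be solvable. The passage to finite index rests on a theorem that extends any two monomorphisms to monomorphisms with images of finite index without enlarging their equalizer.
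\end{abstract}

\maketitle

\section{Introduction}

The fixed subgroup of an automorphism of a free group is a special case of the \emph{equalizer}
$$
\Eq(g,h) := \{ x \in F \mid g(x) = h(x) \}
$$
of two homomorphisms $g,h : F \to F'$ of finitely generated free groups. It is natural to ask how much of the theory of fixed subgroups survives in this generality, see \cite{CS}, \cite{CL2}, \cite{GT}, \cite{St2}. In this article we deal with the algorithmic side of this question when both $g$ and $h$ are injective.

The \emph{Post correspondence problem} for free groups asks to decide, given $g$ and $h$, whether $\Eq(g,h) \ne 1$, see \cite{CL2}, \cite{MNU}. For free monoids the corresponding problem is unsolvable \cite{Po}, even for injective maps \cite{Le}. This does not carry over to free groups, because an injective map of free monoids may have a kernel when extended to groups, and because inverse letters may create new solutions.

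According to Goldstein and Turner \cite{GT}, the equalizer of two monomorphisms is finitely generated, and Stallings \cite{St2} asked whether its rank can be computed, see also \cite{CL2}. The answer is positive for automorphisms \cite{BM} and for immersions of bouquets of circles \cite{CL1}. Lei and Zhang \cite{LZ} recently showed that this rank can exceed the rank of $F$. Carvalho \cite{Ca} has announced that the Post correspondence problem for free groups is unsolvable in general, for pairs in which one map is injective with image of finite index and the other is not required to be injective. We do not use that result. As far as we know, the case of two monomorphisms has remained open.

Let $F_n$ denote a free group of rank $n$. For $c \in F'$, put $h^c(x) := c^{-1} h(x) c$.

\begin{theorem}\label{Th1}
There are an integer $m \ge 2$ and monomorphisms $g,h : F_{2m-1} \to F_m$, each with image of index $2$, for which both of the following problems are unsolvable.
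\begin{enumerate}
\item[(a)] Given $c \in F_m$, decide whether $\Eq(g,h^c) \ne 1$.
\item[(b)] Given $c,c' \in F_m$, decide whether $c\, g(x) = h(x) c'$ for some $x \in F_{2m-1}$.
\end{enumerate}
\end{theorem}

In other words, there are two subgroups $A, B$ of index 2 in $F_m$ such that one cannot tell whether a given isomorphism $A \to B$ fixes a nontrivial element. Problem (b) is known as the doubly twisted conjugacy problem. Theorem~\ref{Th1} also gives a negative answer to the question of Stallings.

\begin{corollary}\label{Cor}
There is an integer $n$ such that no algorithm decides, given two monomorphisms $F_n \to F_2$ with images of finite index, whether their equalizer is trivial. The rank of the equalizer cannot be computed even if it is known to be $0$ or $1$.
\end{corollary}

The index in Theorem~\ref{Th1} is the least possible. Indeed, if $g$ and $h$ are isomorphisms, then (a) is a question about the fixed subgroup of an automorphism, solved in \cite{BM}, and (b) is the twisted conjugacy problem, solved in \cite{BMMV}. We have not tried to make $m$ or $n$ small.

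We first construct suitable monomorphisms whose images are free factors of subgroups of index 2, and then apply the following general result.

\begin{theorem}\label{Th2}
Suppose that $g,h : F \to F'$ are monomorphisms of finitely generated free groups. Then there are finitely generated free groups $\wh F$, $\wh F'$, containing $F$, $F'$, resp., as free factors, and monomorphisms $\wh g, \wh h : \wh F \to \wh F'$ that extend $g,h$, have images of finite index, and have the following property:
\begin{equation}\label{cons}
\text{if } w \in \wh F, \ \ c,c' \in F' \ \text{ and } \ c\, \wh g(w) = \wh h(w) c', \ \text{ then } \ w \in F .
\end{equation}
In particular, $\Eq(\wh g, \wh h) = \Eq(g,h)$. If $g(F)$ and $h(F)$ are free factors of subgroups of index $N \ge 2$ in $F'$, then the images of $\wh g$ and $\wh h$ can be taken to have index $N$.
\end{theorem}

The idea behind Theorem~\ref{Th2} comes from Ivanov's article \cite{Iv}, in which the rank of the join of two subgroups of infinite index is lowered to 2 while their intersections are preserved. Ivanov finds words that cannot be read in the relevant Stallings graphs and inserts long marker words built from them into the generators, so that no new coincidences can arise. We use this device to go from infinite index to finite index. Every word can be read in a finite covering, so our markers are instead words that cannot be read within either of two complementary free factors. They force many passages from one factor to the other, and a count of these passages replaces the comparison of pullbacks made in \cite{Iv}.

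The other ingredients have classical sources. A computation is encoded by a word that agrees with a shift of itself, as in \cite{Le}, \cite{Po}. It is made reversible by recording its history \cite{Be}, \cite{Le}, and periodic by running it backwards, compare \cite{KO}. The use of integers that are tested only through their residues goes back to Conway \cite{Co}.

\section{Preliminaries}

All graphs are finite. Their edges are oriented, and a path may cross an edge in either direction. A \emph{labeling} of a graph assigns an element of a free group to every edge. It extends to paths and gives a homomorphism of the fundamental group. If all labels are free generators, then the labeling is a map to a bouquet of circles. If this map is an immersion, then reduced paths have reduced labels, see \cite{St1}. We need two standard facts.

\smallskip
(G1) Suppose that a map $\Delta \to \Delta'$ of connected graphs sends edges to edges and is injective on edges. Then it is an immersion, and it embeds $\pi_1(\Delta)$ in $\pi_1(\Delta')$ as a free factor. Indeed, such a map is an identification of vertices followed by the inclusion of a subgraph.

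\smallskip
(G2) Suppose that $X_0$ is a connected subgraph of a graph $X$ that contains all vertices of $X$. Fix a base vertex $o$ and a maximal tree of $X_0$. For an edge $e$ outside $X_0$, let $[e] \in \pi_1(X,o)$ be the element defined by $e$ and this tree. The elements $[e]$, together with any basis of $\pi_1(X_0,o)$, form a basis of $\pi_1(X,o)$. The letters $[e]^{\pm1}$ of a reduced word in this basis correspond, in order, to the crossings of the edges $e^{\pm1}$ by the reduced closed path that represents the word. If $e,e'$ are loops at the same vertex, then a subword $[e][e']$ corresponds to two consecutive crossings.

\smallskip
We now describe the machines to be simulated. A \emph{machine} has a finite set of \emph{states} and a finite set of \emph{instructions}. A \emph{configuration} is a tuple $(q; n_1,n_2,n_3,n_4)$, where $q$ is a state and $n_i \in \Z$ is the content of the $i$th \emph{register}. There are three kinds of instructions, in which $k \in \Z$, $\beta \in \{0,1\}$ and $q_0 \ne q_1$:
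\begin{align*}
&\text{\emph{rotation:}} & (q; k,n_2,n_3,n_4) &\mapsto (q'; n_2,n_3,n_4,k), \\
&\text{\emph{pop:}} & (q; 2k+\beta,n_2,n_3,n_4) &\mapsto (q_\beta; n_2,n_3,n_4,k), \\
&\text{\emph{push:}} & (q_\beta; k,n_2,n_3,n_4) &\mapsto (q'; n_2,n_3,n_4,2k+\beta).
\end{align*}
The states on the left are the \emph{sources} of the instruction and those on the right are its \emph{targets}. We require that every state be a source of at most one instruction and a target of at most one instruction.

A rotation consists of one \emph{transition} from a state to a state. A pop or a push consists of two transitions, indexed by $\beta$. A \emph{computation} is a finite sequence of configurations each of which, except for the first, is obtained from the preceding one by an instruction. It is determined by its first configuration and by its length, which may be zero.

\section{Four Lemmas}

\begin{lemma}\label{mach}
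There are a machine that has at least one pop and at least one push, a state $q_*$, and a nonrecursive set $D$ of nonnegative integers such that the following hold for every $n \ge 0$ and $\ep \in \{0,1\}$. If $n \in D$, then a computation leads from $(q_*; n,0,0,\ep)$ to $(q_*; n,0,0,1-\ep)$. If $n \notin D$, then no computation of positive length leads from $(q_*; n,0,0,\ep)$ to a configuration with state $q_*$.
\end{lemma}

\begin{proof}
Four consecutive instructions restore the order of the registers. Hence, by inserting rotations and new states, we may use pops and pushes that act on any chosen register and leave the others in place. We may also use jumps, which change the state only. We describe the machine in terms of these operations. The inverse of each of them is again such an operation.

Take a Turing machine with tape alphabet $\{0,1\}$ and blank symbol 0 whose halting problem is unsolvable. Store the part of the tape from the scanned cell to the right in register 1, and the rest in register 2, as binary numbers whose least significant bits are nearest to the head. The Turing machine becomes a finite program whose commands either pop a bit and branch on it, or push a prescribed bit. We may assume that there is a single halting state $q_{\rm h}$ and that no arrow of the program enters the initial state $q_*$. Let $D$ be the nonrecursive set of those $n \ge 0$ for which the program halts when started with $n$ and $0$ in its registers.

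Regard the pushing of a prescribed bit as a push whose other source is a new state that is never reached. Whenever several arrows enter the same state, let them end in distinct new states, and merge these into the old state by a binary tree of pushes on register 3. The result is a machine $\mathcal M$ that runs the program on registers 1 and 2. The state $q_*$ is not a target in $\mathcal M$, and $q_{\rm h}$ is not a source.

Add a disjoint copy $\overline{\mathcal M}$ of $\mathcal M$ with all operations inverted. Join $q_{\rm h}$ to its copy $\bar q_{\rm h}$ by a pop on register 4 followed by a push of the opposite bit on register 4. Join $\bar q_*$ to $q_*$ by a jump. If $n \in D$, then the machine runs $\mathcal M$ until it reaches $q_{\rm h}$, changes $\ep$ into $1-\ep$, undoes the run of $\mathcal M$, and returns to $q_*$. If $n \notin D$, then it never leaves $\mathcal M$, and so it never returns to $q_*$.
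\end{proof}

Fix the machine of Lemma~\ref{mach}. Let $F'$ be the free group on the following letters. The \emph{register letters} are $a_{q,j}$, where $q$ is a state and $1 \le j \le 4$, and $b_I$, where $I$ is an instruction. The \emph{separators} are $s_{q,j}$, where $q$ and $j$ are as before, and $t_\tau$, where $\tau$ is a transition. The two transitions of a push have the same letter $t_\tau$. Otherwise all these letters are distinct. A configuration is encoded by the word
$$
W(q; n_1,n_2,n_3,n_4) := a_{q,1}^{n_1} s_{q,1}\, a_{q,2}^{n_2} s_{q,2}\, a_{q,3}^{n_3} s_{q,3}\, a_{q,4}^{n_4} s_{q,4} .
$$

We construct a graph $\Gamma$ with two labelings $g$ and $h$. It has a vertex $o_q$ for every state $q$. For every transition $\tau$ from $q$ to $q'$, belonging to an instruction $I$, we put $p_0 := o_q$, $p_5 := o_{q'}$ and add new vertices $p_1, \dots, p_4$. We add edges $e_j$ from $p_{j-1}$ to $p_j$ for $1 \le j \le 5$, called \emph{links}, and loops $\ell_j$ at $p_j$ for $0 \le j \le 4$. They are labeled as follows, where $j = 1,2,3$ in the table.
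$$
\begin{array}{c|cccccc}
 & \ell_0 & e_1 & \ell_j & e_{j+1} & \ell_4 & e_5 \\ \hline
h & a_{q,1} & s_{q,1} & a_{q,j+1} & s_{q,j+1} & b_I & t_\tau \\
g & b_I & t_\tau & a_{q',j} & s_{q',j} & a_{q',4} & s_{q',4}
\end{array}
$$
There are two exceptions to this description. The two transitions of a pop share the loop $\ell_0$, and in the transition with index $\beta$ we put
\begin{equation}\label{pop}
h(\ell_0) := a_{q,1}^2, \qquad h(e_1) := a_{q,1}^\beta s_{q,1} .
\end{equation}
The two transitions of a push share $p_4$, $\ell_4$ and $e_5$, and in the transition with index $\beta$ we put
\begin{equation}\label{push}
g(\ell_4) := a_{q',4}^2, \qquad g(e_4) := s_{q',3}\, a_{q',4}^\beta .
\end{equation}

Every vertex of $\Gamma$ carries at most one of the loops $\ell_j$. Let $F := \pi_1(\Gamma, o_{q_*})$. The two labelings define homomorphisms $g,h : F \to F'$.

\begin{lemma}\label{ind2}
The homomorphisms $g,h : F \to F'$ are injective, and each of $g(F)$, $h(F)$ is a free factor of a subgroup of index $2$ in $F'$. If $x$ is a reduced path in $\Gamma$, then the separators in each of the reduced words $g(x)$, $h(x)$ correspond, in order and with the same signs, to the crossings of links by $x$.
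\end{lemma}

\begin{proof}
We first consider $h$. For every pop, subdivide $\ell_0$ by a vertex $p_0^*$ into two edges labeled $a_{q,1}$. In the transition with index 1, slide the initial vertex of $e_1$ along the first of these edges to $p_0^*$, so that the label of $e_1$ becomes $s_{q,1}$. We obtain a graph $\Gamma_h$ whose edges are labeled by single letters, and a label-preserving homotopy equivalence $\Gamma \to \Gamma_h$.

For every pop, give \emph{parity} 1 to the vertex $p_0^*$ and to the vertices $p_1, \dots, p_4$ of the transition with index 1. Give parity 0 to all other vertices. We claim that
\begin{itemize}
\item[($*$)] every letter labels at most two edges; if it labels two, then their initial vertices have different parities, and so do their terminal vertices.
\end{itemize}
The letters $a_{q,j}$, $s_{q,j}$ occur as $h$-labels only in the instruction with source $q$, and $b_I$, $t_\tau$ occur only in their own instruction. In a rotation or a push, every letter occurs at most once. In a pop, each $t_\tau$ occurs once, and the two edges labeled $a_{q,1}$ go from $p_0$ to $p_0^*$ and back. Each of the remaining letters occurs once in either transition, on an edge both of whose ends have parity equal to the index of the transition. This proves ($*$).

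By ($*$), all edges with the same label change the parity by the same amount. Let $\chi : F' \to \Z/2\Z$ send a letter to this amount, and send unused letters to 0. Since there is a pop, $\chi \ne 0$. Sending every vertex to its parity defines a label-preserving map from $\Gamma_h$ to the two-sheeted covering of the bouquet that corresponds to $\ker \chi$. By ($*$), this map is injective on edges. It follows from (G1), applied to the connected components of $\Gamma_h$, that the labeling of $\Gamma_h$ is an immersion and that $h$ embeds $F$ in $\ker\chi$ as a free factor.

If a reduced path $x$ in $\Gamma$ crosses a link and the next link that it crosses is the inverse one, then a nontrivial power of a loop lies between the two crossings. Hence no links cancel when the image of $x$ in $\Gamma_h$ is reduced. Since the links are exactly the edges of $\Gamma_h$ labeled by separators, the last claim of the lemma holds for $h$.

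Now consider $g$. For every push, subdivide $\ell_4$ by a vertex $p_4^*$ into two edges labeled $a_{q',4}$. In the transition with index 1, slide the terminal vertex of $e_4$ back to $p_4^*$, so that the label of $e_4$ becomes $s_{q',3}$. Give parity 1 to $p_4^*$ and to the vertices $p_0, \dots, p_3$ of this transition, and parity 0 to all other vertices.

The letters $a_{q',j}$, $s_{q',j}$ occur as $g$-labels only in the instruction with target $q'$. In a rotation or a pop, every letter occurs at most once. In a push, $s_{q',4}$ occurs once, and the two edges labeled $a_{q',4}$ go from $p_4$ to $p_4^*$ and back. Each of the remaining letters occurs once in either transition, on an edge both of whose ends have parity equal to the index of the transition. Thus ($*$) holds again. Since there is a push, the rest of the argument is unchanged.
\end{proof}

Consider a path that runs once through a transition $\tau$ from $q$ to $q'$,
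\begin{equation}\label{step}
x = \ell_0^{k_0} e_1\, \ell_1^{k_1} e_2\, \ell_2^{k_2} e_3\, \ell_3^{k_3} e_4\, \ell_4^{k_4} e_5 , \qquad k_0, \dots, k_4 \in \Z .
\end{equation}
It follows from the table and from \eqref{pop}, \eqref{push} that
\begin{equation}\label{hg}
h(x) = W(q; \mu, k_1,k_2,k_3)\, b_I^{k_4} t_\tau , \qquad
g(x) = b_I^{k_0} t_\tau\, W(q'; k_1,k_2,k_3, \nu) .
\end{equation}
Here $\mu = 2k_0 + \beta$ for a pop and $\mu = k_0$ otherwise, while $\nu = 2k_4 + \beta$ for a push and $\nu = k_4$ otherwise.

When $k_0 = k_4$, the two configurations in \eqref{hg} form one step of the machine. Conversely, every step arises in this way from a unique path \eqref{step} with $k_0 = k_4$. The \emph{path of a computation} is the product of the paths of its steps. It is reduced, and it is nontrivial if the computation has positive length.

\begin{lemma}\label{sim}
Suppose that $C$, $C'$ are configurations with states $q$, $q'$, resp., and $x$ is a reduced path in $\Gamma$ from $o_q$ to $o_{q'}$. Then
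\begin{equation}\label{main}
W(C)\, g(x) = h(x)\, W(C')
\end{equation}
if and only if $x$ is the path of a computation from $C$ to $C'$, or $x^{-1}$ is the path of a computation from $C'$ to $C$.
\end{lemma}

\begin{proof}
By \eqref{hg}, the path of one step satisfies \eqref{main}, and hence so does the path of any computation. Moreover, \eqref{main} is unchanged when $(C,x,C')$ is replaced by $(C',x^{-1},C)$. This proves one implication.

Assume \eqref{main}, and let $\ep_1, \dots, \ep_r$ be the signs with which $x$ crosses links. By Lemma~\ref{ind2}, this is also the sequence of signs of separators in $g(x)$ and in $h(x)$. Each of $W(C)$, $W(C')$ contains four separators, all positive. Hence the same number $j \le \min(4,r)$ of pairs of separators cancel on the two sides of \eqref{main}. The signs $\ep_1, \dots, \ep_j$ are negative, and comparison of the remaining signs gives
$$
(\underbrace{+, \dots, +}_{4-j}, \ep_{j+1}, \dots, \ep_r) =
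(\ep_1, \dots, \ep_{r-j}, \underbrace{+, \dots, +}_{4-j}) .
$$
If $j = 0$, this shows that all $\ep_i$ are positive. If $j = r$, then all of them are negative. If $0 < j < r$, then the right side begins with a negative sign, and so $j = 4$. In this case $\ep_{i+4} = \ep_i$ for all $i \le r-4$, and again all $\ep_i$ are negative. Replacing $(C,x,C')$ by $(C',x^{-1},C)$ if necessary, we may assume that all $\ep_i$ are positive. Then no separators cancel in \eqref{main}.

We prove by induction on $r$ that $x$ is the path of a computation from $C$ to $C'$. If $r = 0$, then $x$ is trivial or is a power of the loop at $o_q$. The right side of \eqref{main} ends in a separator, whereas the $g$-label of a nontrivial power of a loop is a nontrivial power of a register letter. Hence $x$ is trivial and $C = C'$.

Let $r > 0$. Exactly one link leaves each of the vertices $p_1, \dots, p_4$ of a transition. Therefore $x = x_1 x_2$, where $x_1$ has the form \eqref{step} for some transition $\tau$ from $q$ to a state $q''$. Comparing the two sides of \eqref{main} up to and including the fifth separator, we obtain from \eqref{hg} that
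$$
W(C)\, b_I^{k_0} t_\tau = W(q; \mu,k_1,k_2,k_3)\, b_I^{k_4} t_\tau .
$$
Thus $C = (q; \mu,k_1,k_2,k_3)$ and $k_0 = k_4$. This means that $x_1$ is the path of the step from $C$ to $C'' := (q''; k_1,k_2,k_3,\nu)$. Canceling the common prefix gives $W(C'') g(x_2) = h(x_2) W(C')$, and the induction hypothesis applies.
\end{proof}

We turn to the marker words needed for Theorem~\ref{Th2}. In the rest of this section, $g,h : F \to F'$ are arbitrary monomorphisms of finitely generated free groups for which there are subgroups
$$
A' = g(F) * R_A , \qquad B' = h(F) * R_B
$$
of the same index $N \ge 2$ in $F'$. By Schreier's formula, $R_A$ and $R_B$ have equal ranks.

Let $X_0$, $Y_0$ be the $N$-sheeted coverings of the bouquet of $F'$ that correspond to $A'$, $B'$. In each of them, denote the base vertex by $o$, fix a maximal tree, and choose a vertex $p \ne o$. Put
$$
\wh F' := F' * \langle y_1, y_2, z \rangle ,
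$$
where $y_1,y_2,z$ are new free generators. Extend $X_0$, $Y_0$ to coverings $X$, $Y$ of the bouquet of $\wh F'$ by adding $3N$ \emph{new edges} to each. In $X$, the edges labeled $y_1$ form a cycle through all $N$ vertices, and those labeled $y_2$ or $z$ are loops. In $Y$, the edges labeled $y_2$ form such a cycle, and those labeled $y_1$ or $z$ are loops. The coverings $X$, $Y$ correspond to subgroups $A$, $B$ of index $N$ in $\wh F'$.

Let $\mathcal B_A$ consist of a basis of $R_A$ and of the elements $[e]$, where $e$ is a new edge of $X$ other than the $z$-loop at $o$. By (G2), $A = g(F) * \langle z \rangle * \langle \mathcal B_A \rangle$. Define $\mathcal B_B$ in the same way, and note that $|\mathcal B_A| = |\mathcal B_B| \ge 5$. Take free groups $U$ with basis $u_1,u_2$ and $V$ with basis $v_1, v_2, \dots$ such that $U * V$ has rank $|\mathcal B_A|$. With one more free generator $d$, put
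$$
P := F * \langle d \rangle , \qquad K := U * V , \qquad \wh F := P * K .
$$

Define isomorphisms $g_0 : \wh F \to A$ and $h_0 : \wh F \to B$ that extend $g$ and $h$ as follows. Put $g_0(d) := z$ and $h_0(d) := z^{-1}$. Let $g_0$ map the basis of $K$ bijectively onto $\mathcal B_A$ so that $u_1$, $u_2$ correspond to the loops of $X$ at $p$ labeled $y_2$, $z$, resp. Let $h_0$ map the basis of $K$ bijectively onto $\mathcal B_B$ so that $v_1$, $v_2$ correspond to the loops of $Y$ at $p$ labeled $y_1$, $z$, resp. The \emph{markers} are the words
$$
u := (u_1u_2)^{4N} \in U , \qquad v := (v_1v_2)^{4N} \in V .
$$
For $w \in \wh F$, let $\|w\|$ be the number of \emph{$K$-syllables} of $w$, that is, of nontrivial factors from $K$ in its normal form with respect to $P * K$.

\begin{lemma}\label{mark}
Suppose that $w_1, w_2 \in \wh F$ and $g_0(w_1) \in F' h_0(w_2) F'$. If the reduced word $w_2$ contains $k$ disjoint occurrences of $v$, then $\|w_1\| \ge 3k$. If the reduced word $w_1$ contains $k$ disjoint occurrences of $u$, then $\|w_2\| \ge 3k$.
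\end{lemma}

\begin{proof}
Assume that $w_2$ contains $k$ disjoint occurrences of $v$. By (G2) applied to $Y$, the reduced word $h_0(w_2)$ contains $k$ disjoint occurrences of $(y_1z)^{4N}$. Multiplication on either side by an element of $F'$ cancels no letters $y_1$, $z$. Hence the reduced word $g_0(w_1)$ also contains $k$ disjoint occurrences of $(y_1z)^{4N}$.

Read $g_0(w_1)$ as a closed path at $o$ in $X$. Wherever one of these occurrences begins, it goes four times around the $y_1$-cycle and crosses the $z$-loop at every vertex it reaches. In particular, it crosses the $z$-loop at $o$ four times, and there is a $y_1$-edge between any two of these crossings. By (G2), the four crossings give four letters $d$ of the reduced word $w_1$, and the $y_1$-edges give letters of $K$ between them. Thus at least three $K$-syllables of $w_1$ lie between the first and the last of these letters $d$. Disjoint occurrences give distinct syllables, and so $\|w_1\| \ge 3k$.

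The second claim is proved in the same way, by reading $(y_2z)^{4N}$ in $Y$, with $d^{-1}$ in place of $d$.
\end{proof}

\section{Proofs of Theorems~\ref{Th1} and \ref{Th2}}

\emph{Proof of Theorem~\ref{Th2}}. We first reduce to the case in which $g(F)$ and $h(F)$ are free factors of subgroups of the same index $N \ge 2$, by the method of Hall \cite{Ha}. Add isolated vertices to the Stallings graphs of $g(F)$ and $h(F)$ so that both have $N$ vertices, for some $N \ge 2$. In each graph, complete the partial permutation defined by every generator of $F'$ to a permutation. Adjoin a new free generator to $F'$ and let it act as an $N$-cycle. We obtain connected $N$-sheeted coverings that contain the Stallings graphs, as required. The theorem for the enlarged group $F'$ implies the theorem for the original one.

We may now use the notation introduced before Lemma~\ref{mark}. Let $\psi_U$ be the automorphism of $\wh F$ that is the identity on $P * V$ and sends $\xi \in U$ to $v \xi v^{-1}$. Let $\psi_V$ be the automorphism that is the identity on $P * U$ and sends $\eta \in V$ to $u \eta u^{-1}$. Define
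$$
\wh g := g_0 \psi_V , \qquad \wh h := h_0 \psi_U .
$$
These are monomorphisms that extend $g$ and $h$, and their images $A$ and $B$ have index $N$ in $\wh F'$. It remains to prove \eqref{cons}.

Suppose that $c\, \wh g(w) = \wh h(w) c'$, where $c,c' \in F'$. Put $w_1 := \psi_V(w)$ and $w_2 := \psi_U(w)$, so that $g_0(w_1) \in F' h_0(w_2) F'$. Both automorphisms fix $P$ pointwise and preserve $K$. Hence they act separately on the $K$-syllables of $w$, and
$$
\|w_1\| = \|w_2\| = \|w\| .
$$
Write $\|w\| = k_U + k_V$, where $k_U$ and $k_V$ are the numbers of $K$-syllables of $w$ that begin with a letter of $U$ and of $V$, resp.

A syllable of the first kind has a normal form $\xi_1 \eta_1 \xi_2 \cdots$ in $U * V$, with nontrivial $\xi_i \in U$ and $\eta_i \in V$. Its image under $\psi_U$ is
$$
v\, \xi_1\, (v^{-1} \eta_1 v)\, \xi_2 \cdots ,
$$
in which every $V$-factor lying between two of the $\xi_i$ is nontrivial. So this image, as a reduced word, begins with $v$. Therefore $w_2$ contains $k_U$ disjoint occurrences of $v$. Similarly, $w_1$ contains $k_V$ disjoint occurrences of $u$. By Lemma~\ref{mark},
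$$
3 \|w\| = 3k_U + 3k_V \le \|w_1\| + \|w_2\| = 2 \|w\| .
$$
Hence $\|w\| = 0$, that is, $w \in P = F * \langle d \rangle$.

Suppose that $w \notin F$, and let $d^k$, $k \ne 0$, be the first power of $d$ in the normal form of $w$. Since $g$ and $h$ are injective, the first power of $z$ in the normal form with respect to $F' * \langle z \rangle$ is $z^k$ for $c\, \wh g(w)$ and is $z^{-k}$ for $\wh h(w) c'$. This contradiction shows that $w \in F$. \qed

\medskip

\emph{Proof of Theorem~\ref{Th1}}. Let $g,h : F \to F'$ be the monomorphisms of Lemma~\ref{ind2}, and apply Theorem~\ref{Th2} to them with $N = 2$. We obtain monomorphisms $\wh g, \wh h : \wh F \to \wh F'$ with images of index 2. If $\wh F'$ has rank $m$, then $\wh F$ has rank $2m-1$. We show that problems (a) and (b) are unsolvable for the pair $\wh g, \wh h$.

For $n \ge 0$, put
$$
C_n := (q_*; n,0,0,0), \quad C_n' := (q_*; n,0,0,1), \quad c_n := W(C_n), \quad c_n' := W(C_n') .
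$$
The words $c_n$, $c_n'$ can be computed from $n$, and they lie in $F'$. By \eqref{cons}, all solutions $x \in \wh F$ of either of the equations
\begin{equation}\label{two}
c_n\, \wh g(x) = \wh h(x)\, c_n , \qquad c_n\, \wh g(x) = \wh h(x)\, c_n'
\end{equation}
lie in $F$. Hence they are described by Lemma~\ref{sim}. The solutions of the first equation form the subgroup $\Eq(\wh g, \wh h^{\,c_n})$.

If $n \in D$, then, by Lemma~\ref{mach}, there are computations from $C_n$ to $C_n'$ and from $C_n'$ to $C_n$. The path of the former solves the second equation in \eqref{two}. The product of the two paths is a nontrivial solution of the first equation.

If $n \notin D$, then no computation of positive length leads from $C_n$ or $C_n'$ to either of these configurations, and $C_n \ne C_n'$. Hence the first equation has only the trivial solution, and the second has no solution.

Thus an algorithm for (a) or for (b) would decide membership in the nonrecursive set $D$. \qed

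\medskip

\emph{Proof of Corollary~\ref{Cor}}. Embed $\wh F' = F_m$ in $F_2$ as a subgroup of index $m-1$, and compose $\wh g$ and $\wh h^{\,c_n}$ with this embedding. The resulting monomorphisms $F_{2m-1} \to F_2$ have images of finite index, and their equalizer is $\Eq(\wh g, \wh h^{\,c_n})$. This subgroup is trivial if $n \notin D$. If $n \in D$, then every computation from $C_n$ to itself is a repetition of the shortest such computation of positive length. By Lemma~\ref{sim}, the equalizer is then infinite cyclic. \qed

\begin{thebibliography}{99}

\bibitem{Be} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem{BMMV} O. Bogopolski, A. Martino, O. Maslakova and E. Ventura, \emph{The conjugacy problem is solvable in free-by-cyclic groups}, Bull. London Math. Soc. \textbf{38} (2006), 787--794.

\bibitem{BM} O. Bogopolski and O. Maslakova, \emph{An algorithm for finding a basis of the fixed point subgroup of an automorphism of a free group}, Internat. J. Algebra Comput. \textbf{26} (2016), 29--67.

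\bibitem{Ca} A. Carvalho, \emph{The Post correspondence problem for free groups is undecidable}, preprint, 2026.

\bibitem{CS} A. Carvalho and P. V. Silva, \emph{On fixed points and equalizers of injective endomorphisms of the free group at infinity}, preprint, arXiv:2604.01107.

\bibitem{CL1} L. Ciobanu and A. D. Logan, \emph{The Post correspondence problem and equalisers for certain free group and monoid morphisms}, in: ICALP 2020, LIPIcs \textbf{168}, 2020.

\bibitem{CL2} L. Ciobanu and A. D. Logan, \emph{Variations on the Post correspondence problem for free groups}, in: Developments in Language Theory 2021, Lecture Notes in Comput. Sci., Springer, 2021.

\bibitem{Co} J. H. Conway, \emph{Unpredictable iterations}, in: Proceedings of the Number Theory Conference, Univ. of Colorado, Boulder, 1972, 49--52.

\bibitem{GT} R. Z. Goldstein and E. C. Turner, \emph{Monomorphisms of finitely generated free groups have finitely generated equalizers}, Invent. Math. \textbf{82} (1985), 283--289.

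\bibitem{Ha} M. Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

\bibitem{Iv} S. V. Ivanov, \emph{On rank of the join of two subgroups in a free group}, arXiv:1608.00617.

\bibitem{KO} J. Kari and N. Ollinger, \emph{Periodicity and immortality in reversible computing}, in: MFCS 2008, Lecture Notes in Comput. Sci. \textbf{5162}, Springer, 2008, 419--430.

\bibitem{Le} Y. Lecerf, \emph{R\'ecursive insolubilit\'e de l'\'equation g\'en\'erale de diagonalisation de deux monomorphismes de mono\"{\i}des libres $\varphi x = \psi x$}, C. R. Acad. Sci. Paris \textbf{257} (1963), 2940--2943.

\bibitem{LZ} J. Lei and T. Zhang, \emph{Colored Stallings graphs and counterexamples to Stallings equalizer conjecture}, preprint, arXiv:2604.24502.

\bibitem{MNU} A. Myasnikov, A. Nikolaev and A. Ushakov, \emph{The Post correspondence problem in groups}, J. Group Theory \textbf{17} (2014), 991--1008.

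\bibitem{Po} E. L. Post, \emph{A variant of a recursively unsolvable problem}, Bull. Amer. Math. Soc. \textbf{52} (1946), 264--268.

\bibitem{St1} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem{St2} J. R. Stallings, \emph{Graphical theory of automorphisms of free groups}, in: Combinatorial Group Theory and Topology, Ann. of Math. Stud. \textbf{111}, Princeton Univ. Press, 1987, 79--105.

\end{thebibliography}

\end{document}
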